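\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}

\begin{document}
\title[Geography of rotation numbers]{Geography of rotation numbers for Legendrians with augmentations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Linearized and bilinearized Legendrian contact homology are defined only when the Chekanov-Eliashberg DGA has an augmentation. We ask which rotation classes allow this, for closed Legendrian submanifolds of $\R^{2n+1}$ with $n=2m-1\equiv 1 \pmod 4$. In characteristic zero, an augmentation forces the top higher Maslov number to vanish, so that a sphere must have rotation number zero. Over a finite field, the rotation number is constrained by a cyclotomic unit. We then realize every multiple of $2^m-1$ by a sphere with an augmentation to $\Z_2$. In $\R^{11}$ and $\R^{19}$, the rotation numbers that occur over $\Z_2$ are exactly the multiples of $7$ and of $31$, respectively.
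\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be a closed, connected Legendrian submanifold of $J^1(\R^n)=\R^{2n+1}$ with vanishing Maslov class. Most computable invariants derived from its Chekanov-Eliashberg DGA \cite{C,EES} require an augmentation, that is, a graded DGA map to a field. One augmentation gives linearized Legendrian contact homology, and two give its bilinearized version \cite{BC}. The possible values of these homologies were determined by Bourgeois, Sabloff and Traynor \cite{BST} and by Bourgeois and Galant \cite{BG}; see \cite{BCo} for integer coefficients. These results prescribe the homology and leave the rotation class of $\Lambda$ aside. We address the geography question that comes before them: which formal classes contain a Legendrian with an augmentation at all?

For knots, Sabloff \cite{Sa} showed that even a $\Z_2$-graded augmentation forces the rotation number to vanish, and Leverson \cite{Le} showed that the existence of an augmentation does not depend on the field. For $n\ge 2$, every formal class contains a loose Legendrian \cite{M}, and the Maslov class of a sphere vanishes automatically. We know of no published restriction on the rotation class of a higher dimensional sphere with an augmentation.

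From now on, $n=2m-1$ with $m\ge 3$ odd. These are the dimensions $n>1$ in which the stable Gauss map $\Lambda\to U/O$ of a sphere can have infinite order. The ring $H^*(U/O;\Q)$ is an exterior algebra on primitive classes $\mu_1,\mu_5,\mu_9,\dots$, where $\mu_1$ is the Maslov class. The integral $\mu_n[\Lambda]$ is the \emph{higher Maslov number} of $\Lambda$, an invariant of oriented Legendrian cobordism \cite{Au}. If $\Lambda$ is a sphere, its rotation class relative to the standard unknot is an integer $r(\Lambda)\in\pi_n(U)=\Z$, the \emph{rotation number}. Every integer occurs, and $\mu_n[\Lambda]$ is a fixed nonzero multiple of $r(\Lambda)$. The formal isotopy class of a sphere is determined by $r$ and the Thurston-Bennequin invariant $tb$ \cite[Appendix A]{M}.

Our first result extends Sabloff's theorem to all these dimensions.

\begin{Thm}\label{thm:A}
Let $\Lambda\subset\R^{2n+1}$ be a closed, connected, spin Legendrian submanifold with vanishing Maslov class. If its DGA has an augmentation to a field of characteristic zero, then $\mu_n[\Lambda]=0$. In particular, if $\Lambda$ is a sphere, then $r(\Lambda)=0$.
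\end{Thm}

In positive characteristic the constraint is arithmetic.

\begin{Thm}\label{thm:B}
Let $\Lambda\subset\R^{2n+1}$ be a Legendrian sphere with an augmentation to a finite field $k$. Let $\zeta\in k$ be a root of unity whose order $M>1$ is a power of an odd prime, and set
$$
c_m(\zeta)=\prod_{a=1}^{M-1}(1+\zeta^a)^{a^{m-1}}\in k^\times .
$$
Then $c_m(\zeta)^{r(\Lambda)}$ is an $M$th power in $k$.
\end{Thm}

An augmentation can be composed with any field extension, so this also constrains augmentations to $\Z_2$, the coefficient field of \cite{BST,BG}. Over that field, Theorem~\ref{thm:A} fails in every dimension under consideration.

\begin{Thm}\label{thm:C}
Every formal isotopy class of Legendrian spheres in $\R^{2n+1}$ whose rotation number is divisible by $2^m-1$ contains a Legendrian with an augmentation to $\Z_2$.
\end{Thm}

\begin{Cor}\label{cor:D}
A formal isotopy class of Legendrian spheres in $\R^{2n+1}$ with rotation number $r$ contains a Legendrian with an augmentation
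\begin{enumerate}
\item[(i)] to a given field of characteristic zero, if and only if $r=0$;
\item[(ii)] to $\Z_2$, when $n=5$, if and only if $7$ divides $r$;
\item[(iii)] to $\Z_2$, when $n=9$, if and only if $31$ divides $r$.
\end{enumerate}
\end{Cor}

When $r\neq0$, the spheres of Theorem~\ref{thm:C} have infinite order in the oriented Legendrian cobordism group. They have no generating family and no orientable Lagrangian filling, even an immersed one. Augmentations not induced by fillings were known in high dimensions \cite{Go2}, but here the whole formal class excludes fillings, as well as augmentations in characteristic zero. Two questions remain open. Over $\Z_2$, we have matched the bounds of Theorems~\ref{thm:B} and~\ref{thm:C} only for $n=5$ and $n=9$. In odd characteristic, we do not construct examples with $r\ne0$.

The obstructions come from a class $\theta\in K_n(\Z)[\frac12]$ attached to a sphere of rotation number one. An augmentation produces a sheaf with singular support $\Lambda$, and an index theorem for such sheaves shows that $r\theta$ dies in the $K$-theory of the field. To compute $\theta$, we build a Legendrian from the functions $t|w|^2+\operatorname{Re}(w^M)$. Its Gauss map is given by a line bundle, and its sheaf has a cyclotomic unit as monodromy. The examples come from a second construction, which compares rotation invariant functions on a disk and on $\R P^2$.

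Several earlier works lie behind this approach. For sheaves with coefficients in a ring, the known obstructions on the Gauss map are the local ones of Guillermou \cite{Gu}, in degrees $1$ and $2$. Over the sphere spectrum, Jin \cite{J} found further ones, which are torsion. Kragh \cite{Kr} and Abouzaid, Courte, Guillermou and Kragh \cite{ACGK} used generating functions and B\"okstedt's theorem on the Hatcher-Waldhausen map to constrain Gauss maps of exact Lagrangians; see \cite{AIS,CS} for recent work on Legendrians with generating functions. Those results suggested that algebraic $K$-theory should see the Gauss map. Our index theorem is in the spirit of Beilinson \cite{Be} and of Dwyer, Weiss and Williams \cite{DWW}. The product $c_m(\zeta)$ is a form of Soul\'e's cyclotomic element \cite{So}, and our calculation is an algebraic analogue of the calculation of higher torsion for circle bundles \cite{I}.

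Section~\ref{sec:prelim} sets up formal Legendrians and recalls the passage from augmentations to sheaves. Section~\ref{sec:index} proves the index theorem. Section~\ref{sec:geog} contains the two constructions and the proofs of the results stated above.

\section{Formal Legendrians, sheaves and augmentations}\label{sec:prelim}

\subsection{Formal Legendrians}

A \emph{formal Legendrian} over a manifold $B$ consists of a manifold $\Lambda$ of the same dimension, a proper map $\pi:\Lambda\to B$, a stable isomorphism $\rho:T\Lambda\otimes\C\to\pi^*TB\otimes\C$, and a \emph{grading}, that is, a real lift of the argument of $\det(\rho)^2$. A Legendrian in $J^1(B)$ which is proper over $B$ and has a Maslov potential is an example. We call $\Lambda$ \emph{spin} if $w_2(T\Lambda-\pi^*TB)=0$. A \emph{bordism} is a formal Legendrian over $B\times\R$ which is a product outside $B\times[0,1]$. Between closed Legendrians, we require it to be compact over $B\times[0,1]$. Shifting the grading by one gives the inverse bordism class, by means of a cusp.

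A Legendrian in $J^1(B)$ is \emph{tame} if it is embedded and $\pi$ is proper with finite fibers. Generic Legendrian immersions are embeddings, and their projections have finite fibers because nonisolated critical points of functions have infinite codimension. By the $h$-principle for Legendrian immersions \cite{EM}, every formal Legendrian is therefore represented by a tame Legendrian. Likewise, every bordism between tame Legendrians is represented by a tame Legendrian in $J^1(B\times\R)$.

A map $g:\Lambda\to U$ \emph{twists} $\rho$ into $g\rho$. We write $\Sigma_r$ for the standard unknot twisted in a ball by $r\in\pi_n(U)$. Up to a shift, this is the formal Legendrian underlying any sphere with rotation number $r$. By connected sum, twisting any formal Legendrian in a ball by $r$ adds $\Sigma_{\pm r}$ to its bordism class. In particular $\Sigma_r$ is bordant to $r\Sigma_1$, by a spin bordism.

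For a complex line bundle $L$ on a connected space $Y$, let $g_L:Y\times[0,1]\to U$ be multiplication by $e^{2\pi it}$ on $L$. This extends to the Bott isomorphism $x\mapsto g_x$ from $\widetilde{KU}(Y)$ to $[\Sigma Y,SU]$.

\subsection{Generating families}

Let $E\to B$ be a bundle whose fibers are compact manifolds, possibly with boundary. Let $V$ be its vertical tangent bundle, and fix a metric and a connection. Let $s$ be a section of $V$, transverse to zero and without zeros on the boundary. The normal bundle of its zero set $Z_s$ is identified with $V$ by $ds$, which gives a real isomorphism $\varphi_s:TZ_s\oplus V\to TB\oplus V$. We set
$$
\rho_s=\bigl(1\oplus(-i)\bigr)\circ(\varphi_s\otimes\C).
$$
The argument of $\det(\rho_s)^2$ is constant, so $Z_s$ is a spin formal Legendrian. A homotopy of $s$ without zeros on the boundary gives a spin bordism. The next lemma allows us to find the bordism class of a generating family by deforming its gradient through arbitrary vector fields.

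\begin{Lem}\label{lem:formal}
\begin{enumerate}
\item[(i)] If $s$ is the fiberwise gradient of a generating family $f$, then $\rho_s$ is canonically homotopic to the formal structure of the Legendrian generated by $f$. If the Hessian splits off a nondegenerate vertical summand $A$, then on that summand the homotopy is the segment from $1$ to $-iA^{-1}$.
\item[(ii)] Let $B=Y\times[0,1]$. Suppose that along a component of $Z_s$ the vertical derivative $A$ of $s$ is invertible, and symmetric for $t=0,1$. Relative to its ends, this component is a covering of $B$, twisted by the loop formed by $-iA^{-1}$ and the two segments.
\item[(iii)] In (ii), suppose that $V$ is a complex line bundle $L$ and that $A$ is multiplication by $u(t)$, where $u$ runs from the negative to the positive real axis in the closed upper half plane. Then the loop is $g_L$. The reverse path gives $g_L^{-1}$.
\end{enumerate}
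\end{Lem}

\begin{proof}
Write the Hessian of $f$ on $TB\oplus V$ as $H=\left(\begin{smallmatrix}Q&D^T\\D&A\end{smallmatrix}\right)$. Then $TZ_s=\ker(D,A)$, and the Legendrian has $\rho(b,v)=b+i(Qb+D^Tv)$. The complex matrix
$$
\begin{pmatrix}1+iQ&iD^T\\D&A\end{pmatrix}
=\operatorname{diag}(i,1)\bigl(H-i\operatorname{diag}(1,0)\bigr)
$$
restricts to $\rho$ on $TZ_s$ and induces $ds$ on the quotient. Its composite with $\varphi_s$ thus represents $\rho\oplus1$. Now deform $\operatorname{diag}(1,0)$ to the identity, and then $H$ to zero. The matrix stays invertible, since a symmetric matrix with definite imaginary part is invertible, and it ends at $\operatorname{diag}(1,-i)$. On a split summand the resulting path consists of nonnegative combinations of $1$ and $-iA^{-1}$. This proves (i).

In (ii), $\varphi_s$ is homotopic to $1\oplus A^{-1}$, and the claim follows.

In (iii), we may take $|u|=1$. On $L\otimes_\R\C=L\oplus\overline L$ we have $-iA^{-1}=(-i\overline u,-iu)$. The first segment runs from $1$ to $i$ and the last one from $-i$ to $1$. The total change of argument is therefore $\frac\pi2+\pi+\frac\pi2=2\pi$ on $L$, and $\frac\pi2-\pi+\frac\pi2=0$ on $\overline L$.
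\end{proof}

We normalize gradings so that the Maslov potential given by a generating family is the Morse index.

\subsection{Sheaves and augmentations}

Let $R$ be $\Z$ or a field. A \emph{sheaf} means an object of the derived $\infty$-category of sheaves of $R$-modules, with perfect stalks. We regard $J^1(B)$ as the part $\{\tau>0\}$ of the cosphere bundle of $B\times\R_z$, where $\tau$ is dual to $z$. The constant sheaf $R_{\ge a}$ on $\{z\ge a\}$ then has singular support $\{\,z=a\,\}\subset J^1(B)$, away from the zero covectors.

For $\Lambda\subset J^1(B)$ and $U\subset B$ open, let $\cF(U)=\cF_\Lambda(U)$ be the category of sheaves on $U\times\R$ that vanish below the front and have singular support in $\Lambda$. Above the front, such a sheaf $F$ is a local system $F_\infty$ on $U$. It is \emph{simple} if its microstalks along $\Lambda$ are free of rank one, up to shift. The shifts then define a Maslov potential. If $\Lambda$ is closed and $B=\R^n$, then $F_\infty=0$, since some vertical line misses the front.

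Let $f:E\to\R$ be a generating family. Let $a<b$ be regular values of every $f_x$, and suppose that $f_x|_{\partial E_x}$ has no critical value in $[a,b]$. Consider the direct image sheaf with stalks
\begin{equation}\label{eq:gfsheaf}
H^*(\{f_x\le z\},\{f_x\le a\};R),\qquad a\le z\le b,
\end{equation}
extended constantly in $z$ outside this range. It is simple along the Legendrian generated by the critical points with values in $(a,b)$, and it has no other singular support \cite[Sections 5.4 and 7.5]{KS}.

Holomorphic curves enter this paper only through the following consequence of known results.

\begin{Prop}\label{prop:dictionary}
Let $\Lambda\subset J^1(\R^n)$ be closed, connected and spin, with vanishing Maslov class, and let $k$ be a field. If the DGA of $\Lambda$ has an augmentation to $k$, then $\cF_\Lambda(\R^n)$ contains a simple sheaf of $k$-modules. If $\Lambda$ is a sphere, the converse holds.
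\end{Prop}

\begin{proof}
By \cite[Corollary 6.15]{GPS}, the sheaves with singular support in $\Lambda$ that vanish at infinity are the modules over the wrapped Floer algebra of a linking disk of $\Lambda$. The underlying complex of a module is the microstalk. By the Legendrian surgery isomorphism (\cite{EL} and \cite[Theorems 1.1 and 1.2]{AE}), which we use with coefficients in $k$, this algebra is quasi-isomorphic to the Chekanov-Eliashberg DGA with coefficients in chains on the based loop space of $\Lambda$. The latter maps to the ordinary DGA. An augmentation thus gives a module of rank one, hence a simple sheaf.

For a sphere, the DGA with loop space coefficients is freely generated by the Reeb chords and one generator $y$ of degree $n-1$, and the ordinary DGA is its quotient by $y$. A module of rank one is given by a graded DGA map to $k$, and this map kills $y$ for degree reasons.
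\end{proof}

\section{Index classes in algebraic $K$-theory}\label{sec:index}

We write $K(\mathcal C)$ for the algebraic $K$-theory spectrum of a stable category $\mathcal C$, \emph{with $2$ inverted}, and we set $K_R=K(\operatorname{Perf}R)$. A local system $H$ of perfect complexes on $B$ has a class $[H]\in K_R^0(B)$, and a unit $u\in R^\times$ has a class $\{u\}\in\pi_1K_R$. The aim of this section is to show that $[F_\infty]$ depends only on the microlocalization of $F$.

Let $\Lambda\subset J^1(B)$ be tame. For $b\in B$, let $\cF_b=\varinjlim_{U\ni b}\cF(U)$. Over a small neighborhood of $b$, the Legendrian is a disjoint union of branches $\Lambda_p$, indexed by the points $p\in\pi^{-1}(b)$.

\begin{Lem}\label{lem:local}
For each $p\in\pi^{-1}(b)$ there is an object $F_p\in\cF_b$ which is simple along $\Lambda_p$ and has no other singular support. Ordered by the heights $z(p)$, these objects form a full exceptional collection of $\cF_b$.
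\end{Lem}

\begin{proof}
The branch $\Lambda_p$ has a local generating family $f(x,v)$, and $v=0$ is an isolated critical point of $f_b$. By Sard's theorem, the level set $\{f_b=z(p)\}$ is transverse to the boundary of some small ball around $0$. Applying \eqref{eq:gfsheaf} to this ball and to a short interval around $z(p)$ gives $F_p$.

Suppose that $c$ is not one of the heights. Every $F\in\cF_b$ lies in a functorial triangle $F'\to F\to F''$, where $F'$ vanishes below $c$, and $F''$ agrees with $F$ below $c$ and is constant in $z$ above $c$. For any two objects $F,G$ we have $\Hom(F',G'')=0$. Indeed, $G''$ is pulled back from the base near the support of $F'$, and $F'$ has no compactly supported cohomology along vertical lines. We thus obtain a semiorthogonal decomposition by heights. It remains to treat the sheaves whose singular support over $b$ lies at a single height $z_0$.

Let $G$ be such a sheaf and let $z(p)=z_0$. The sheaf $F_p$ is cohomologically constructible, because its sections, with or without compact support, over a small box whose top and bottom avoid the front do not depend on the box. So we have Sato's triangle \cite[Chapter IV]{KS}
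$$
D'F_p\otimes G\to\mathcal{H}om(F_p,G)\to\dot\pi_*\mu hom(F_p,G),
$$
where $D'$ is the dual and $\dot\pi$ is the projection of the cosphere bundle. Take sections along $\{b\}\times\R$. The middle term gives $\Hom_{\cF_b}(F_p,G)$. On this line, $D'F_p$ and $G$ are tensor products of perfect complexes with $R_{(z_0,\infty)}$ and $R_{[z_0,\infty)}$ respectively. The first term therefore has no cohomology. Hence $\Hom_{\cF_b}(F_p,G)=\mu hom(F_p,G)_p$, which is the microstalk of $G$ at $p$, up to shift.

It follows that the $F_p$ of height $z_0$ are exceptional and mutually orthogonal. Moreover, the cone of the evaluation map $\bigoplus_p\Hom(F_p,G)\otimes F_p\to G$ has no singular support and vanishes for $z\ll0$, so it is zero.
\end{proof}

Let $\mathcal N\subset\pi^{-1}\cF$ be the subsheaf of categories on $\Lambda$ whose stalk at $p$ consists of the objects with no singular support at $p$. Let $\cM$ be the sheafification of the quotient $\pi^{-1}\cF/\mathcal N$, and let $\mu:\cF\to\pi_*\cM$ be the projection. By Lemma~\ref{lem:local}, $\mathcal N_p$ is generated by the $F_q$ with $q\ne p$, and $\cM_p\simeq\operatorname{Perf}R$ is generated by $F_p$. The natural functor from $\cM$ to the Kashiwara-Schapira stack of $\Lambda$, with perfect microstalks, is thus an equivalence.

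We use the following theorem of Guillermou \cite[Part 10]{Gu}, also stated in \cite[Theorem 3.3]{CS}. If $\Lambda$ is spin, or if $R=\Z_2$, then $\cM(\Lambda)$ has a simple object with any given Maslov potential. Any two such objects differ by tensoring with a local system of rank one.

\begin{Thm}\label{thm:index}
Each $\cL\in\cM(\Lambda)$ has a class $\pi_!\cL\in K_R^0(B)$, with support in $\pi(\Lambda)$, such that:
\begin{enumerate}
\item[(i)] $\pi_!(\mu F)=[F_\infty]$ for every $F\in\cF(B)$.
\item[(ii)] $\pi_!$ is additive under disjoint unions and changes sign under the shift. It commutes with extension of scalars and with pullback by submersions $B'\to B$, including open embeddings.
\item[(iii)] If $\cL$ is simple and $\lambda$ is a rank one local system with holonomy in $\{\pm1\}$, then $\pi_!(\cL\otimes\lambda)=\pi_!\cL$.
\item[(iv)] Suppose that the Legendrian product $\Lambda_1\times\Lambda_2\to J^1(B_1\times B_2)$ is embedded. Simple objects $\cL_1,\cL_2$ have a simple product $\cL_1*\cL_2$, compatible with tensoring by local systems, and $\pi_!(\cL_1*\cL_2)=\pi_!\cL_1\times\pi_!\cL_2$.
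\end{enumerate}
\end{Thm}

\begin{proof}
Let $\cK_B$ be the sheaf of spectra on $B$ associated with $U\mapsto K(\cF(U))$. Let $\cK_\Lambda$ be the sheaf on $\Lambda$ associated with $O\mapsto K(\cM(O))$. The functors $\mu$ and $F\mapsto F_\infty$ induce maps
\begin{equation}\label{eq:zigzag}
\pi_*\cK_\Lambda\longleftarrow\cK_B\longrightarrow\underline{K_R},
\end{equation}
where the last sheaf is constant. Since $K$-theory commutes with filtered colimits and $\pi$ is proper, the stalk of the left map at $b$ is
$$
K(\cF_b)\to\prod_{p\in\pi^{-1}(b)}K(\cM_p).
$$
This is an equivalence, by Lemma~\ref{lem:local} and Waldhausen's additivity theorem. On a manifold, a map of sheaves of spectra which is an equivalence on stalks is an equivalence. So we can invert the left map in \eqref{eq:zigzag}. We define $\pi_!\cL$ as the image of the section $[\cL]$ of $\pi_*\cK_\Lambda$. This sheaf vanishes outside $\pi(\Lambda)$, which gives the statement on supports. Property (i) holds by construction.

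The inclusion $\cF_{\Lambda_1}\subset\cF_{\Lambda_1\sqcup\Lambda_2}$, extension of scalars and pullback by a submersion are exact functors on the categories $\cF$. They commute with $F\mapsto F_\infty$ and preserve $\mathcal N$. They therefore induce maps between the diagrams \eqref{eq:zigzag}, which proves (ii).

A simple object $\cL$ identifies $\cK_\Lambda$ with the constant sheaf $\underline{K_R}$, and $[\cL\otimes\lambda]$ with $[\lambda]\in K_R^0(\Lambda)$. If the holonomy is in $\{\pm1\}$, then $[\lambda]-1$ is pulled back from the reduced cohomology of $\R P^\infty$. This vanishes because $2$ is inverted, which proves (iii).

For (iv), let $F_1*F_2$ be the direct image of $F_1\boxtimes F_2$ under addition of the two $z$-coordinates. This map is proper on the support. By \cite[Section 5.4]{KS}, the singular support of $F_1*F_2$ lies in the Legendrian product of the singular supports. Since $R_{\ge a}*R_{\ge b}=R_{\ge a+b}$, we have $(F_1*F_2)_\infty=F_{1,\infty}\boxtimes F_{2,\infty}$, and the product of simple sheaves is simple. This biexact functor descends to the categories $\cM$ and induces a pairing of the diagrams \eqref{eq:zigzag}.
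\end{proof}

For a tame spin Legendrian $\Lambda$, we define
$$
\kappa(\Lambda)=\pi_!\cL\in K_\Z^0(B),
$$
where $\cL$ is any simple object over $\Z$ with the given Maslov potential. By (iii), the choice of $\cL$ does not matter.

The class $\kappa$ is invariant under spin bordisms. Indeed, a tame spin bordism $W$ has a class $\kappa(W)\in K^0_\Z(B\times\R)=K^0_\Z(B)$, and by (ii) this class restricts to the classes of both ends. Hence $\kappa$ is defined for all spin formal Legendrians. The same argument applies to $\pi_!(\cL\otimes\lambda)$, for a local system $\lambda$ over a field which extends to $W$. For a closed Legendrian over $\R^n$, these classes have compact support, and we regard them as elements of $\pi_nK_R$. We set
$$
\theta=\kappa(\Sigma_1)\in K_n(\Z)[\tfrac12].
$$

\begin{Cor}\label{cor:sphere}
If a Legendrian sphere with rotation number $r$ has an augmentation to a field $k$, then $r\theta$ maps to zero in $K_n(k)[\frac12]$.
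\end{Cor}

\begin{proof}
After a small isotopy the sphere $\Lambda$ is tame. Proposition~\ref{prop:dictionary} gives a simple sheaf $F$ with $F_\infty=0$. Since $\Lambda$ is simply connected, $\mu F$ is obtained from a simple object over $\Z$ by extension of scalars. By Theorem~\ref{thm:index}, the image of $\kappa(\Lambda)=\pm r\theta$ is $[F_\infty]=0$.
\end{proof}

To compute $\theta$, we extend it to an operation on topological $K$-theory. For a map $g:B\to SU$, let $\Theta(g)\in K^0_\Z(B)$ be the class $\kappa$ of the zero section twisted by $g$. It depends only on the homotopy class of $g$, and $\Theta(1)=1$.

By Theorem~\ref{thm:index}(ii), $\Theta$ is natural under submersions. It is then natural under embeddings, by restricting to a tubular neighborhood and using its projection. Every smooth map is an embedding followed by a submersion, so $\Theta$ is natural under all maps. By thickening, it is defined on finite complexes. For a connected finite complex $Y$, we obtain a natural map
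$$
\Psi:\widetilde{KU}(Y)\to K_\Z^{-1}(Y),\qquad\Psi(x)=\Theta(g_x)-1 .
$$
It is additive, by naturality under the pinch map of $\Sigma Y$. The zero section over $S^n$, twisted by a generator of $\pi_n(U)$, is spin bordant to the union of the untwisted zero section and $\Sigma_{\pm1}$. Therefore
\begin{equation}\label{eq:psi}
\Psi\text{ sends a generator of }\widetilde{KU}(S^{2m-2})\text{ to }\pm\theta .
\end{equation}

\section{Geography of rotation numbers}\label{sec:geog}

\subsection{A Legendrian with cyclotomic monodromy}

Let $C$ be a cyclic group of odd order $M\ge3$. Let $Y=\widetilde Y/C$ be a lens space, with $\widetilde Y$ a sphere of dimension at least $3$, and let $q:\widetilde Y\to Y$ be the covering. For a generator $\gamma$ of $C$, let $L_\gamma$ be the flat line bundle on $Y$ associated with the character $\gamma\mapsto e^{2\pi i/M}$. Note that $L_\gamma=(L_{\gamma^2})^{2}$.

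\begin{Prop}\label{prop:cyclo}
Let $k$ be a field containing a root of unity $\zeta$ of order $M$. Let $\psi$ be the rank one local system on $Y$ given by $\gamma\mapsto\zeta$. For some integer $e$, we have in $K_k^{-1}(Y)$
\begin{equation}\label{eq:cyclo}
\Psi(L_\gamma-L_{\gamma^2})=\pm\sum_{a=1}^{M-1}[\psi^a]\{1+\zeta^a\}+e\sum_{a=1}^{M-1}[\psi^a]\{\zeta^a\}.
\end{equation}
\end{Prop}

\begin{proof}
We construct a Legendrian over $Y\times S^1$ with a simple sheaf over $\Z$, and compute its class $\kappa$ in two ways.

\emph{The generating family.} On a disk bundle of large radius in $L_\gamma$, consider
$$
f_t(w)=t|w|^2+\operatorname{Re}(w^M),\qquad-1\le t\le1.
$$
In each fiber, $f_1$ has a minimum at the origin, and $f_{-1}$ has a maximum there. Both functions have $M$ further critical points, which are saddles permuted freely by $C$. Their saddle loci are thus copies of $\widetilde Y$.

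Fix a small generic function $h$ on $\widetilde Y$. At both ends, perturb the family so that the critical values of the saddles are shifted by $h$, without moving the critical points. Make the family constant near $t=\pm1$ and generic elsewhere. It then generates a tame Legendrian. Let $F$ be the sheaf \eqref{eq:gfsheaf} over $\Z$ for the interval $[-2,2]$.

The set $\{f_t\le-2\}$ in a fiber consists of $M$ contractible valleys. Hence $F_\infty=H[-1]$, where $H$ is the dual of the local system $H_1(\text{disk},\text{valleys})$, which is free of rank $M-1$. At the two ends, Morse theory gives
\begin{align*}
F|_{t=1}&=\fib\bigl(\Z_{\ge0}\to q_*\Z_{\ge c+h}\bigr),\\
F|_{t=-1}&=\fib\bigl(q_*\Z_{\ge-c+h}\to\Z_{\ge0}\bigr)[-1],
\end{align*}
where $\pm c$ are the critical values of the saddles. Each of the two maps lies in a group $H^0(\widetilde Y)=\Z$. It is a generator, because $F_\infty$ is free and concentrated in one degree.

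So the Legendrians and the sheaves at the two ends do not depend on $\gamma$. We can therefore glue the family for $\gamma$ to the reverse of the family for $\gamma^2$. We obtain a tame Legendrian $\Lambda\subset J^1(Y\times S^1)$ with a simple sheaf, still denoted by $F$.

\emph{The monodromy.} For $t=1$, each saddle joins the origin to one valley. For $t=-1$, each saddle joins two adjacent valleys, which differ by the action of $\gamma$. In the bases given by the saddles, transport in homology from $t=-1$ to $t=1$ is therefore the isomorphism
$$
\Z[C]\big/\textstyle\bigl(\sum_{g\in C}g\bigr)\to\ker(\Z[C]\to\Z)
$$
given by multiplication by $1-\gamma$, up to a factor in $\pm C$. For the other family it is multiplication by $1-\gamma^2$, up to such a factor. The monodromy of $H$ around $S^1$ is thus $(1+\gamma)^{\pm1}$, up to a factor in $\pm C$. Replacing $\gamma$ by $\gamma^{-1}$ does not change this description.

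\emph{The bordism class.} The gradient of $f_t$ is $2tw+M\overline w^{M-1}$. Relative to the ends, deform it to the $C$-equivariant vector field
$$
s_u(w)=2uw+M\overline w^{M-1},
$$
where $u$ runs from $-1$ to $1$ along the upper unit semicircle. All zeros of $s_u$ are nondegenerate. By Lemma~\ref{lem:formal}, the origin contributes $Y\times[-1,1]$ twisted by $g_{L_\gamma}$. The other zeros contribute $\widetilde Y\times[-1,1]$, twisted by a loop which is constant along $\widetilde Y$. This loop has winding number zero, because the Morse index is $1$ at both ends. It is therefore null-homotopic.

Gluing the two families, we find that $\Lambda$ is bordant to the union of two pieces. The first is the zero section twisted by $g_{L_\gamma-L_{\gamma^2}}$, with even potential. The second is the mapping torus $T$ of a deck transformation of $\widetilde Y$, viewed as an untwisted covering of $Y\times S^1$ with odd potential.

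This bordism is spin. Indeed, it consists of two spin parts, glued along a space homotopy equivalent to two copies of $Y\sqcup\widetilde Y$. That space has $H^1(\,\cdot\,;\Z_2)=0$, so the Mayer-Vietoris sequence shows that $w_2$ vanishes.

\emph{Conclusion.} Apply Theorem~\ref{thm:index}(i) to $F$. Apply it also to the direct image of the sheaf $\Z_{\ge h'}$ on $T\times\R$, for a generic function $h'$ on $T$. We obtain
$$
-[H]=\kappa(\Lambda)=\Theta(g_{L_\gamma-L_{\gamma^2}})-[H_T]
$$
in $K^0_\Z(Y\times S^1)$, where $H_T$ is the permutation local system of $T$.

After extending scalars to $k$, the local systems $H$ and $H_T$ split along $Y$ into the $\psi^a$, with $a\ne0$ in the case of $H$. A summand $\psi^a$ with monodromy $u\in k^\times$ around $S^1$ contributes $[\psi^a]\{u\}$ to the summand $K_k^{-1}(Y)$ of $K_k^0(Y\times S^1)$. Since $\{-1\}=0$, formula \eqref{eq:cyclo} follows.
\end{proof}

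\subsection{Constraints for Legendrian spheres}

\begin{Prop}\label{prop:detect}
Let $k$, $\zeta$ and $M$ be as in Theorem~\ref{thm:B}. If $r\theta$ maps to zero in $K_n(k)[\frac12]$, then $c_m(\zeta)^r$ is an $M$th power in $k$.
\end{Prop}

\begin{proof}
Let $P=S^1\cup_Me^2$ be the Moore space. Choose a connected $C$-covering of $P$ for which $L_{\gamma^2}$ is the pullback of the Hopf bundle under the collapse $P\to S^2$. On the product $P^{m-1}$, let $L_i$ and $\psi_i$ be the pullbacks of $L_{\gamma^2}$ and $\psi$ from the $i$th factor. We have $(L_i-1)^2=0$. We also have $([\psi_i]-1)^2=0$, since on $P$ this square lies in the image of $H^2(P;K_2(k))=0$.

For each subset $I\subset\{1,\dots,m-1\}$, the sum of the coverings pulled back from the factors in $I$ is classified by a map $P^{m-1}\to Y$, provided $\dim Y$ is large. Pull back \eqref{eq:cyclo} by these maps, and add the results with signs $(-1)^{m-1-|I|}$.

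On the left, $\Psi$ is applied to
$$
\prod_i(L_i^2-1)-\prod_i(L_i-1)=(2^{m-1}-1)\prod_i(L_i-1).
$$
The last product is the pullback of a generator under the collapse $\sigma:P^{m-1}\to S^{2m-2}$. On the right, $[\psi^a]$ is replaced by
$$
\prod_i([\psi_i^a]-1)=a^{m-1}\prod_i([\psi_i]-1).
$$
The term with coefficient $e$ disappears, because $m$ and $M$ are odd and so $\sum_aa^m\equiv0\pmod M$. Using \eqref{eq:psi}, we obtain
\begin{equation}\label{eq:theta}
(2^{m-1}-1)\,\sigma^*\theta=\pm\{c_m(\zeta)\}\prod_{i=1}^{m-1}([\psi_i]-1)\quad\text{in }K_k^{-1}(P^{m-1}).
\end{equation}

The class $[\psi]-1\in\widetilde K_k^0(P)=K_2(k;\Z/M)$ is a Bott element $\beta$. By the calculations of Quillen and Browder (\cite{Q}, \cite{Br}, see also \cite[Chapter IV]{W}), the map
$$
k^\times/(k^\times)^M\to K_{2m-1}(k;\Z/M),\qquad u\mapsto\{u\}\beta^{m-1},
$$
is an isomorphism. Products in $K$-theory with coefficients in $\Z/M$ are pullbacks of external products along a stable map $\Sigma^2P\to P\wedge P$. Hence the vanishing of $\{u\}\prod_i([\psi_i]-1)$ implies that $u$ is an $M$th power. Multiplying \eqref{eq:theta} by $r$ proves the proposition.
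\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Combine Corollary~\ref{cor:sphere} and Proposition~\ref{prop:detect}.
\end{proof}

\begin{Prop}\label{prop:infinite}
The class $\theta\in K_n(\Z)[\frac12]$ has infinite order.
\end{Prop}

\begin{proof}
Let $M=3^j$. The abelian field $\Q(e^{2\pi i/M})$ contains no cube root of $3$. By Chebotarev's theorem, there is a prime $p\equiv1\pmod M$ such that $3$ is not a cube in $k=\mathbb F_p$. Choose $\zeta\in k$ of order $M$, and set
$$
d=\prod_{a=1}^{M-1}(1-\zeta^a)^{a^{m-1}}.
$$
Since $m-1$ is even, $a^{m-1}$ is congruent to $1$ modulo $3$ when $3\nmid a$, and to $0$ otherwise. Modulo cubes, $d$ is therefore equal to $\prod_{3\nmid a}(1-\zeta^a)=3$. So $d$ generates the cyclic group $k^\times/(k^\times)^M$ of order $M$.

From $1+\zeta^a=(1-\zeta^{2a})/(1-\zeta^a)$ we get $c_m(\zeta)^{2^{m-1}}=d^{\,1-2^{m-1}}$ in this group. If $r\theta=0$, Proposition~\ref{prop:detect} then shows that $3^j$ divides $(2^{m-1}-1)r$. This holds for every $j$, so $r=0$.
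\end{proof}

\subsection{Constraints for general Legendrian submanifolds}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We may assume that $\Lambda$ is tame. Let $k$ be the target of the augmentation, and let $F$ be the simple sheaf given by Proposition~\ref{prop:dictionary}. Write $\mu F=\cL\otimes\lambda$, where $\cL$ is simple over $\Z$ and $\lambda$ is a rank one local system over $k$. The holonomy of $\lambda$ lies in a finitely generated subgroup $A\subset k^\times$. By Theorem~\ref{thm:index}(i), $\pi_!(\cL\otimes\lambda)=0$.

Consider the bordism ring of closed formal Legendrians over Euclidean spaces, equipped with a spin structure and a map to $BA$. By the Pontryagin-Thom construction, its rationalization is $H_*(SU/SO\times BA;\Q)$. This is an exterior algebra, generated by circles mapping to $BA$ and by the spheres $\Sigma_1$ of dimensions $5,9,13,\dots$. So for some $N>0$ and $a\in\Z$, the union of $N$ copies of $(\Lambda,\lambda)$ is bordant to the union of $a\Sigma_1$ and of products of two Legendrians of positive dimension. The primitive class $\mu_n$ vanishes on such products. It therefore suffices to show that $a=0$.

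Each product can be made embedded by rescaling one factor, so that the two factors have no Reeb chords of equal length. Bordism invariance and Theorem~\ref{thm:index}(iv) then give a relation
$$
a\theta+\sum_jx_jy_j=0\quad\text{in }K_n(k)[\tfrac12],
$$
where all the $x_j$ and $y_j$ have positive degree. Since $K$-theory commutes with filtered colimits, such a relation holds over a finitely generated $\Q$-subalgebra of $k$. That algebra maps to a number field $k_0$, so we may replace $k$ by $k_0$.

As $n$ is odd, one of $x_j,y_j$ has positive even degree. By Borel's theorem \cite{Bo}, the groups $K_{2i}(k_0)$ are torsion for $i>0$. Hence $a\theta$ is torsion in $K_n(k_0)[\frac12]$. The kernel of $K_n(\Z)\to K_n(k_0)$ is torsion, by the localization sequence and the transfer \cite{W}. Proposition~\ref{prop:infinite} now gives $a=0$.
\end{proof}

\subsection{A family of Legendrians in characteristic two}

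We turn to the examples. In this subsection $k=\Z_2$.

\begin{Prop}\label{prop:example}
There is a closed Legendrian $\Lambda\subset J^1(\R^n)$, possibly disconnected, which has a simple sheaf over $\Z_2$ and is bordant to $\Sigma_{\pm(2^m-1)}$.
\end{Prop}

\begin{proof}
Let $Y=(S^2)^{m-1}$, and let $L$ be the tensor product of the Hopf bundles of the factors. A product of spheres embeds in Euclidean space as a hypersurface, so $Y\times\R$ is an open subset of $\R^n$. We shall construct $\Lambda$ and its sheaf over a compact part of $Y\times\R$, as a path of sheaves on $Y\times\R_z$ that starts and ends at zero.

\emph{The circle bundle.} Let $S$ be the unit circle bundle of $L^2$. Let $h:S\to\R$ be a small generic function, and let $G$ be the sheaf \eqref{eq:gfsheaf} that it generates. Since $c_1(L^2)$ is even, $G_\infty\cong k\oplus k[-1]$. Since $H^1(Y;k)=0$, the two projections are the only nonzero maps from $G_\infty$ to $k$ and to $k[-1]$.

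For any sheaf $F$ and any $a$ above its front, we have $\Hom(F,k_{\ge a}[j])=\Hom(F_\infty,k[j])$. For $1\le a<b$, the two projections therefore define a sheaf
$$
G_{a,b}=\fib\bigl(G\to k_{\ge a}[-1]\oplus k_{\ge b}\bigr).
$$
It is simple along the Legendrian of $h$ and along two horizontal sheets, and it vanishes for large $z$.

We now use two families of functions, parametrized by $t\in[0,1]$ and invariant under the action of $U(1)$ induced by scalar multiplication on $L$. Whenever an end of a family has a critical circle, this circle bundle is $S$. We add to the function an extension of $h$ which is constant in the normal direction near $S$ and is cut off further away. For $0<t<1$ we perturb the families generically.

\emph{The first family.} On the disk bundle of radius $2$ in $L^2$, take
$$
|w|^4+(2-4t)|w|^2+t .
$$
For $t=0$ there is a single minimum, at height $0$. For $t=1$ there is a circle of minima at height $0$ and a maximum at height $1$. The sheaf $F$ of this family has $F_\infty=k$, and we set $\widehat F=\fib(F\to k_{\ge4})$.

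For $t=0$ we have $\widehat F=k_{[0,4)}$. For $t=1$, the sheaf $F$ is the fiber of a map $G\to k_{\ge1}[-1]$, which is nonzero because $F_\infty=k$. Hence $\widehat F=G_{1,4}$ there.

\emph{The second family.} On the $\R P^2$-bundle $P(L\oplus\R)$, take
$$
(1-2t)\,\frac{x^2}{|w|^2+x^2}.
$$
The line at infinity $\{x=0\}$ is equivariantly isomorphic to $S$. The action has one fixed point $[0:1]$, with tangent space $L$. Let $F'$ be the sheaf of this family.

For $t=0$, the circle consists of minima, and $F'$ is the fiber of a map $G\to k_{\ge1}[-1]$. For $t=1$, the circle consists of maxima, and $F'$ is the fiber of a map $k_{\ge-1}\to G$. The latter uses the Thom isomorphism for the normal bundle of the circle. That bundle is not orientable, and this is where characteristic two is needed.

Each of these two maps lies in a group of order two, and is zero because $H^1(\R P^2;k)\ne0$. Thus
$$
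F'|_{t=0}=G\oplus k_{\ge1}[-2],\qquad F'|_{t=1}=G[-1]\oplus k_{\ge-1}.
$$
Choose an isomorphism $F'_\infty\cong k\oplus k[-1]\oplus k[-2]$, and set
$$
\widehat F'=\fib\bigl(F'\to k_{\ge4}\oplus k_{\ge3}[-1]\oplus k_{\ge2}[-2]\bigr).
$$
The result does not depend on the isomorphism chosen. Indeed, a map $k[-i]\to k[-j]$ of local systems vanishes unless $i\ge j$, and in that case it extends to a map $k_{\ge4-i}[-i]\to k_{\ge4-j}[-j]$. At each end we may therefore use the splitting displayed above, and we find
$$
\widehat F'|_{t=0}=G_{3,4}\oplus k_{[1,2)}[-2],\qquad
\widehat F'|_{t=1}=G_{2,3}[-1]\oplus k_{[-1,4)} .
$$

\emph{Closing up.} Concatenate these families as follows:
\begin{multline*}
0\rightsquigarrow k_{[0,4)}\overset{\widehat F}{\rightsquigarrow}G_{1,4}\rightsquigarrow G_{3,4}\oplus k_{[1,2)}[-2]
\overset{\widehat F'}{\rightsquigarrow}G_{2,3}[-1]\oplus k_{[-1,4)}\\
\rightsquigarrow G_{1,4}[-1]\overset{\widehat F[-1]}{\rightsquigarrow}k_{[0,4)}[-1]\rightsquigarrow0 .
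\end{multline*}
The family $\widehat F[-1]$ is run backwards. Along the unlabeled arrows, $G$ is kept fixed, the horizontal sheets are moved vertically, and direct summands of the form $k_{[a,b)}[j]$ are created or destroyed at cusps. For generic speeds, the resulting Legendrian $\Lambda$ is embedded. It is closed and carries a simple sheaf.

\emph{The bordism class.} Use invariant metrics, and let $X$ be the vertical vector field generating the action of $U(1)$. It is orthogonal to the gradient of every invariant function. In each of the three labeled families, we replace the gradient by the following path of vector fields, which has the same ends. First add $\tau X$, with $\tau$ increasing from $0$ to $1$. Next remove $h$, run through the gradients of the invariant family plus $X$, and restore $h$. Finally, decrease $\tau$ to $0$. Since $h$ is small, the only zeros are the fixed point and, during the first and last stages, the zeros of $\nabla h+\tau X$ on $S$.

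Along the latter zeros, the normal line of $S$ contributes the automorphism $-iA^{-1}$, where $A$ is the normal Hessian. The segment from $1$ to $-iA^{-1}$ in Lemma~\ref{lem:formal}(i) is defined over all of $S$. So the normal line can be discarded, apart from its effect on the grading.

These zeros therefore assemble into two closed formal Legendrians, one on each side of the second family. Each is the zero set of a vector field $\nabla h+\tau(t)X$ on $S\times\R$, with $\tau=1$ for large $|t|$. Deforming $\tau$ to the constant function $1$ removes all the zeros. Both formal Legendrians are thus null-bordant.

What remains is the union of the fixed point sheets and the horizontal sheets. It is a product $Y\times\Gamma$, with $\Gamma$ a closed curve, twisted along three intervals. At a fixed point with tangent space $L^j$, the derivative of our vector field is multiplication by a number in the closed upper half plane. By Lemma~\ref{lem:formal}(iii), the twists are:
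\begin{center}
\begin{tabular}{c|ccc}
family & critical point & parity of the potential & twist\\
\hline
$\widehat F$ & minimum to maximum & even & $g_{L^2}^{-1}$\\
$\widehat F'$ & maximum to minimum & even & $g_L$\\
$\widehat F[-1]$, backwards & maximum to minimum & odd & $g_{L^2}$
\end{tabular}
\end{center}
Write $g_{L^j}=g_{L^j-1}\,g_1$ and absorb the constant loops $g_1$ into the formal structure of $\Gamma$, which is then graded.

For $x\in\widetilde{KU}(Y)$, let $\Phi(x)$ be the bordism class over $\R^n$ of the product of $Y$ with the unknot in $J^1(\R)$, twisted by $g_x$ on a sheet of even potential. By a surgery on the curve, twisting any sheet $Y\times[0,1]$ of potential $d$ by $g_x$ adds $(-1)^d\Phi(x)$ to the bordism class. In particular $\Phi$ is additive, and
$$
[\Lambda]=[Y\times\Gamma]+\Phi(L-1)-2\Phi(L^2-1).
$$

Since $KU^{-1}(Y)=0$, the stable trivialization of $TY\otimes\C$ is unique. It therefore extends when any factor $S^2$ of $Y$ is filled in by a ball. Hence $[Y\times\Gamma]=0$, and $\Phi(x)=0$ whenever $x$ is pulled back from a product of fewer factors.

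Let $x_i$ be the reduced Hopf class of the $i$th factor. Then $L^j=\prod_i(1+jx_i)$, so that $\Phi(L^j-1)=j^{m-1}\Phi(x_1\cdots x_{m-1})$. The map $g_{x_1\cdots x_{m-1}}$ can be supported in a ball, where it generates $\pi_n(U)$. So $\Phi(x_1\cdots x_{m-1})=\pm[\Sigma_1]$, and $[\Lambda]=\pm(1-2^m)[\Sigma_1]$.
\end{proof}

\subsection{Geography for Legendrian spheres}

To turn these examples into spheres, we use two results.

The first is the existence theorem of Eliashberg, Ganatra and Lazarev \cite[Theorem 4.2 and Remark 4.3]{EGL}. Consider a formal Lagrangian embedded cobordism in the symplectization of $\R^{2n+1}$, with $n\ge2$. Suppose that it is genuine near its negative end and that each component has nonempty positive end. Then it is formally isotopic, relative to the negative end, to an embedded exact Lagrangian cobordism.

The second is Li's cobordism functor \cite{Li1,Li2}. Let $W$ be such a cobordism from $\Lambda_-$ to $\Lambda_+$. A sheaf in $\cF_{\Lambda_-}(\R^n)$, together with an extension $\cL$ of its microlocalization over $W$, determines a sheaf in $\cF_{\Lambda_+}(\R^n)$ with microlocalization $\cL|_{\Lambda_+}$.

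\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $r$ be a multiple of $2^m-1$. Take several distant copies of the Legendrian of Proposition~\ref{prop:example}, with their sheaves shifted by one if necessary. We obtain a Legendrian $\Lambda_-$ with a simple sheaf $F$ over $\Z_2$, and a bordism $W$ from $\Lambda_-$ to $\Sigma_r$. After interior connected sums, we may assume that $W$ is connected.

The bordism $W$ defines a formal Lagrangian immersion into the symplectization, which is genuine near $\Lambda_-$. As in \cite[proof of Corollary 4.5]{EGL}, its double points can be removed through the positive end. The first result above then realizes $W$ as an embedded exact Lagrangian cobordism from $\Lambda_-$ to a Legendrian sphere $\Lambda_+$ with rotation number $r$.

The grading of $\Lambda_-$ extends over $W$. Over $\Z_2$, a grading determines a unique simple microlocal sheaf, so $\mu F$ extends over $W$ as well. Li's functor gives a simple sheaf for $\Lambda_+$, and Proposition~\ref{prop:dictionary} gives an augmentation to $\Z_2$.

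It remains to adjust the formal isotopy class. Up to a sign depending only on $n$, we have $tb(\Lambda_+)-tb(\Lambda_-)=\chi(W)$ \cite{Go1}. Taking the connected sum of $W$ with $S^2\times S^{n-1}$ or with $S^3\times S^{n-2}$ changes $\chi(W)$ by $+2$ or $-2$, and does not change $r$. Spheres with the same rotation number are regularly homotopic, so their invariants $tb$ have the same parity. Since $r$ and $tb$ determine the formal isotopy class, we reach every class with rotation number $r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
In (i), necessity is Theorem~\ref{thm:A}. For sufficiency, repeat the previous proof with $\Lambda_-$ empty and $W$ the connected sum of a ball with products of spheres. Such a $W$ is spin, so it carries a simple microlocal sheaf over any field.

In (ii) and (iii), sufficiency is Theorem~\ref{thm:C}. For necessity, apply Theorem~\ref{thm:B} to the field with $2^m$ elements, with $M=2^m-1$ and $\zeta$ a generator of the multiplicative group. The only nonzero $M$th power is $1$, and $M$ is prime. It therefore suffices to check that $c_m(\zeta)\ne1$.

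Write $1+\zeta^a=\zeta^{l(a)}$. Then $l(2a)=2l(a)$, so that $a^{m-1}l(a)$ is constant modulo $M$ on each orbit of $a\mapsto2a$. Each orbit has $m$ elements.

For $m=3$, take $\zeta^3=\zeta+1$. The orbits are represented by $1$ and $3$, with $l(1)=3$ and $l(3)=1$. Hence $c_3(\zeta)=\zeta^{3(3+9)}=\zeta\neq1$.

For $m=5$, take $\zeta^5=\zeta^2+1$. Representatives of the six orbits give:
\begin{center}
\begin{tabular}{c|cccccc}
$a$ & 1 & 3 & 5 & 7 & 11 & 15\\
\hline
$l(a)$ & 18 & 29 & 2 & 22 & 19 & 24\\
$a^4l(a) \bmod 31$ & 18 & 24 & 10 & 29 & 16 & 17
\end{tabular}
\end{center}
The last row sums to $21$ modulo $31$. Hence $c_5(\zeta)=\zeta^{5\cdot21}=\zeta^{12}\ne1$.
\end{proof}

\end{document}
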